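\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bC{\mathbb C}
\newcommand\cU{\mathcal U}
\newcommand\cL{\mathcal L}
\newcommand\cG{\mathcal G}
\newcommand\q{\mathfrak q}
\newcommand\isom{\overset\sim\to}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Isom{Isom}
\DeclareMathOperator\Inn{Inn}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Frob{Frob}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\rank{rank}

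\begin{document}

\title{The absolute Grothendieck conjecture\\ with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathcal O_{K,S}$ be a ring of $S$-integers in which two prime numbers are invertible. The set $S$ may be finite. We prove that every outer isomorphism between the \'etale fundamental groups of two hyperbolic curves over such rings comes from a unique isomorphism of schemes. The same holds in all higher dimensions for hyperbolic polycurves of strictly decreasing type. We also prove that every connected normal scheme of dimension at least $2$, flat and of finite type over $\bZ$, has a basis of open subschemes which are functorially determined by their fundamental groups. The main tool is a local-global principle for isomorphisms of Galois groups, which we deduce from $p$-adic transcendence theory.
\end{abstract}

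\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a normal scheme over the ring $\mathcal O_{K,S}$ of $S$-integers of a number field $K$, and $\Pi_X$ its \'etale fundamental group, regarded as a profinite group with no further structure. When $S$ contains all primes, one recovers $K$ from $\Pi_X$ by the Neukirch-Uchida theorem, and then, in favourable cases, $X$ by a relative anabelian theorem. The aim of this paper is to do the same when $S$ is finite, that is, for schemes of finite type over $\bZ$. We prove the following two statements.
\begin{itemize}
\item[(A)] For $i=1,2$, let $X_i$ be a hyperbolic curve, or a hyperbolic polycurve of strictly decreasing type, over $\mathcal O_{K_i,S_i}$. If two prime numbers are invertible on $X_1$ and one on $X_2$, then
\[\Isom(X_1,X_2)\isom\Isom(\Pi_{X_1},\Pi_{X_2})/\Inn(\Pi_{X_2}).\]
\item[(B)] Let $X$ be connected, normal, flat and of finite type over $\bZ$, with $\dim X\geq2$. Then $X$ has a basis of affine open subschemes $U$ with the following property. For every connected normal $V$, flat and of finite type over $\bZ$ with an invertible prime, each isomorphism $\Pi_V\isom\Pi_U$ determines a morphism $V\to U$. This morphism is an isomorphism when $V$ also belongs to one of these bases.
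\end{itemize}

The generalizations of the Neukirch-Uchida theorem to $G_{K,S}$ in \cite{Iv2} and \cite{Shi1} rest on the Chebotarev density theorem, and need $S$ to have positive upper density. In the previous work \cite{SY}, Shimizu and Yamaguchi proved the relative version of (A) for curves. They deduced a semi-absolute version when the invertible primes have upper density $1$. With two invertible primes they recovered the geometric generic fibre, and they pointed out that their method goes no further for lack of a Neukirch-Uchida theorem. Statement (A) removes the density assumption. Statement (B) is a version over $\bZ$ of the existence of anabelian neighbourhoods, predicted by Grothendieck \cite{Gr} and proved for smooth varieties over finitely generated extensions of $\bQ$ by Schmidt and Stix \cite{SS}. It allows singular points and points of positive characteristic.

In \S1, we prove that an isomorphism of Galois groups comes from an isomorphism of fields if it does so locally at $p$ and preserves Frobenius elements at one other prime (Theorem \ref{lg}). The units of both fields then span the same $p$-adic space. This is exactly the limiting case of a theorem of Waldschmidt and Masser, and one additional split prime takes us past the limit. The way we pass from $\bZ_p$-extensions to fields is adapted from \cite{Shi1}, \S3. A different application of $p$-adic transcendence to the Neukirch-Uchida theorem, conditional on a form of Schanuel's conjecture, is given in \cite{Shi2}.

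In \S2, we show that finitely many suitable primes force the local hypothesis at $p$ on a pro-$p$ quotient (Proposition \ref{prop-p}).

In \S3, we recover from $\Pi_X$ the Galois group of the constants and its decomposition groups, using \cite{CC}, \cite{Iv1} and \cite{Shi1}.

In \S4, we verify the hypotheses of Theorem \ref{lg} for hyperbolic curves. This step follows \cite{SY} and uses a theorem from the preprint \cite{MTs} of Mochizuki and Tsujimura, which is not needed for (B). The passage to polycurves follows an idea of Hoshi \cite{Ho}.

In \S5, we construct the neighbourhoods in (B). Their rings of functions are encoded in their units, in the tradition of von Staudt's constructions and of the use of Kummer theory in \cite{Na} and \cite{Ta}.

In \S6, we prove (A) and (B) (Theorems \ref{A} and \ref{B}). Two limits should be noted. We do not prove the analogue of (A) for $\Spec\mathcal O_{K,S}$ itself. In (B) we obtain a retraction, as \cite{SS} does for homotopy types, and we do not claim that every isomorphism of groups is geometric.

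\section*{Notations}
\begin{itemize}
\item Homomorphisms and generators of profinite groups are topological. For a profinite group $G$, we write $G^{\rm ab}$, $G^{(p)}$ and $G^\Sigma$ for its maximal abelian, pro-$p$ and pro-$\Sigma$ quotients.

\item We write $G(N/K)$ for the Galois group of $N/K$ and $G_K$ for the absolute Galois group of $K$. The completion of an infinite algebraic extension of $\bQ$ means the union of the completions of its subfields of finite degree.

\item A set $S$ of primes of a number field $K$ always contains the archimedean primes. We write $K_S$ for the maximal extension unramified outside $S$, and $G_{K,S}=G(K_S/K)$.

\item Let $\sigma:G(N_1/K_1)\isom G(N_2/K_2)$. For a subextension $L_1$ of $N_1/K_1$, we write $L_2$ for the fixed field of $\sigma(G(N_1/L_1))$, and say that $L_1$ and $L_2$ correspond. A map $\tau$ between objects on which the two groups act is $\sigma$-equivariant if $\tau\gamma=\sigma(\gamma)\tau$ for all $\gamma$.

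\item An arithmetic scheme is a connected normal scheme $X$, flat and of finite type over some $\mathcal O_{K,S}$. We write $P_X$ for the set of prime numbers invertible on $X$. We write $K_X$ (resp. $\Omega_X$) for the algebraic closure of $\bQ$ in the function field of $X$ (resp. of its universal covering). We set $G_X=G(\Omega_X/K_X)$ and $\Delta_X=\Ker(\Pi_X\to G_X)$. Thus $\Delta_X$ is the image of the geometric fundamental group of the generic fibre.

\item A hyperbolic curve of type $(g,r)$ over a scheme $B$ is the complement $X$ of a finite \'etale divisor of degree $r$ in a smooth proper curve over $B$ with geometrically connected fibres of genus $g$, where $2g-2+r>0$. We set $b(X/B)=2g+\max(r-1,0)$ and $\Delta_{X/B}=\Ker(\Pi_X\to\Pi_B)$.

\item A hyperbolic polycurve over $B$ is a scheme $X$ admitting a tower of hyperbolic curves $X=X^d\to\dots\to X^1\to X^0=B$ with $d\geq1$. It is of strictly decreasing type if the tower can be chosen with $b(X^1/X^0)>\dots>b(X^d/X^{d-1})$. Every hyperbolic curve is of this type.
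\end{itemize}

\section{A local-global principle for isomorphisms of Galois groups}

In this section, fix a prime number $p$ and an embedding $\overline\bQ\subset\bC_p$. For a number field $L$, we set
\[H(L)=\Hom(G_L,\bQ_p),\qquad I(L)=\Hom(L,\overline\bQ).\]
If $M/L$ is finite Galois, restriction identifies $H(L)$ with $H(M)^{G(M/L)}$. We call $\psi\in H(L)$ primitive if it lies in $H(L')$ for no proper subfield $L'$ of $L$. When $M\supset L$ is Galois over $\bQ$, this means that the stabilizer of $\psi$ in $G(M/\bQ)$ is $G(M/L)$.

\begin{lem}\label{codim}
Let $L$ be totally imaginary and $L'\subsetneq L$. Then $H(L')$ has codimension at least $[L:\bQ]/4$ in $H(L)$.
\end{lem}
\begin{proof}
We have $\dim H(L)=r_2(L)+1+\delta(L)$, where $\delta(L)$ is the dimension of the kernel of $\log:\mathcal O_L^\times\otimes\bQ_p\to L\otimes\bQ_p$ (\cite{NSW}, (10.3.20)). Clearly $\delta(L')\leq\delta(L)$. Moreover $r_2(L)=[L:\bQ]/2$ and $r_2(L')\leq[L:\bQ]/4$.
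\end{proof}

\begin{definition}
A Galois extension $N$ of a number field $K$ is $p$-saturated if it contains every $\bZ_p$-extension of every finite subextension. An isomorphism $\sigma:G(N_1/K_1)\isom G(N_2/K_2)$ is good at a prime number $l$ if there is a $\sigma$-equivariant bijection $v\mapsto v'$ between the primes of $N_1$ and $N_2$ above $l$ such that $[K_{1,v}:\bQ_l]=[K_{2,v'}:\bQ_l]$ and $\sigma$ maps the Frobenius lifts at $v$ onto those at $v'$.
\end{definition}

Being good at $l$ passes to corresponding open subgroups and quotients. In particular, it identifies the primes above $l$ of corresponding finite subextensions.

\begin{lem}\label{faithful}
Let $N/K$ be $p$-saturated, with $N$ totally imaginary. Let $\alpha$ be an automorphism of $N$ which preserves every finite Galois subextension $L$ and acts trivially on each $H(L)$. Then $\alpha=1$. This applies in particular if $\alpha$ commutes with $G(N/K)$.
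\end{lem}
\begin{proof}
Apply Lemma \ref{codim} to the fixed field of $\alpha$ in a totally imaginary $L$. For the last assertion, note that $H(L)=\Hom(G(N/L),\bQ_p)$.
\end{proof}

Let $\cU$ be the group of algebraic numbers which are units at all primes above $p$, tensored with $\bQ$, and $\cU_0$ the subspace spanned by the global units. These are semisimple discrete $G_\bQ$-modules. The $p$-adic logarithm is injective on $\cU$. We write $\cL\subset\bC_p$ for its image.

\begin{theorem}[Waldschmidt, Masser \cite{Wa}]\label{wm}
Let $V$ and $Y$ be finite-dimensional $\bQ$-vector spaces, $Y\to V\otimes_\bQ\cL$ a linear map, and $\mu>0$. Assume that, for every quotient $V''$ of $V$, the image of $Y$ in $V''\otimes\cL$ has $\bQ$-dimension at least $\mu\dim V''$. Then the image of $Y$ spans a $\bC_p$-subspace of $V\otimes\bC_p$ of dimension at least $\frac{\mu}{1+\mu}\dim V$.
\end{theorem}

The matrix form in \cite{Da} is the case where the image of $Y$ has dimension $\mu\dim V$. The general case follows by applying it to a quotient $V''$ for which the ratio of the two dimensions is minimal, and using induction on the kernel.

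We identify $L\otimes\bC_p$ with $\bC_p^{I(L)}$, and write $W(L)$ for the subspace spanned by $\log\mathcal O_L^\times$. Through the reciprocity map at $p$, each $\psi\in H(L)$ defines a linear form on $\bC_p^{I(L)}$ with
\[\langle\psi,\log u\rangle=\psi(\operatorname{rec}_p(u)),\qquad u\in(\mathcal O_L\otimes\bZ_p)^\times.\]
By class field theory, the common kernel of these forms is $W(L)$. If $x\in L^\times$ is a unit at $p$, the reciprocity law gives $\langle\psi,\log x\rangle=-\sum_{w\nmid p}\ord_w(x)\psi(\Frob_w)$.

Now let $N_1/K_1$ and $N_2/K_2$ be $p$-saturated, and let $\sigma$ be good at the primes of a set $T\not\ni p$. For corresponding finite subextensions, $\sigma$ induces $\sigma_*:H(L_1)\isom H(L_2)$. If $x_i\in L_i^\times$ are units outside $T$ with the same divisor above $T$, then
\begin{equation}\label{rec}
\langle\psi,\log x_1\rangle=\langle\sigma_*\psi,\log x_2\rangle\qquad\text{for all }\psi\in H(L_1).
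\end{equation}

\begin{theorem}\label{lg}
For $i=1,2$, let $K_i$ be a number field and $N_i/K_i$ a $p$-saturated extension with $N_i$ totally imaginary. Let $\sigma:G(N_1/K_1)\isom G(N_2/K_2)$ satisfy the following conditions:
\begin{itemize}
\item[(a)] There is a $\sigma$-equivariant isomorphism of $\bQ_p$-algebras $N_1\otimes\bQ_p\isom N_2\otimes\bQ_p$.
\item[(b)] $\sigma$ is good at some prime number $l\neq p$.
\end{itemize}
Then there is a unique $\sigma$-equivariant isomorphism of fields $N_1\isom N_2$.
\end{theorem}
\begin{proof}
Uniqueness follows from Lemma \ref{faithful}.

Let $E_1,E_2$ be corresponding finite subextensions. By (a), $E_1\otimes\bQ_p\simeq E_2\otimes\bQ_p$, and we identify $I(E_1)$ with $I(E_2)$ accordingly. By functoriality of local class field theory, $\langle\psi,\cdot\rangle=\langle\sigma_*\psi,\cdot\rangle$. Hence, if $x_i\in\mathcal O_{E_i}[1/l]^\times$ have the same divisor, \eqref{rec} gives
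\begin{equation}\label{diff}
\log x_1-\log x_2\in W(E_1).
\end{equation}

Take corresponding finite Galois subextensions $L_i/K_i$ which are totally imaginary of degree $n>8$ over $\bQ$. Fix a prime $w$ of $L_1$ above $l$ and a finite Galois extension $M/\bQ$ containing $L_1L_2$. Set $H'=\{\psi\in H(L_1)\mid\psi(\Frob_w)=0\}$.

\medskip
\noindent\emph{Claim. If $\psi_1\in H'$ and $\psi_2=\sigma_*\psi_1$ are both primitive, then $\psi_2\in\bQ_p\cdot g\psi_1$ in $H(M)$ for some $g\in G(M/\bQ)$.}
\medskip

We may assume that the $\psi_i$ have image $\bZ_p$. Take $k\geq1$ so large that the $n$ conjugates of each $\psi_i$ remain distinct in $\Hom(G_M,\bZ/p^k)$. Let $E_i/L_i$ be the extension with group $C=\bZ/p^k$ defined by $\psi_i$, and $e\in\bQ[C]$ the idempotent belonging to the faithful characters. Set
\[V=e\bQ^{I(E_1)}=e\bQ^{I(E_2)},\qquad d=\dim V=n(p^k-p^{k-1}).\]
The actions of $G_\bQ$ on $I(E_1)$ and on $I(E_2)$ make $V$ into two representations $V_1$ and $V_2$. Over $\overline\bQ$, $V_i$ is the sum of the representations $\Ind_{L_i}^\bQ(\eta\circ\psi_i)$, with $\eta$ a faithful character of $C$. These are irreducible by the choice of $k$, and their characters are Galois conjugate. So $V_i$ is isotypic over $\bQ$.

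We set
\begin{align*}
Z_i&=e(\mathcal O_{E_i}[1/l]^\times\otimes\bQ)=\Hom_{G_\bQ}(V_i^*,\overline\bZ[1/l]^\times\otimes\bQ),\\
Y_i&=e(\mathcal O_{E_i}^\times\otimes\bQ)=\Hom_{G_\bQ}(V_i^*,\cU_0).
\end{align*}
By the unit theorem, $\dim Y_i=d/2$. The quotients $Z_i/Y_i$ are both identified with the $e$-part of the space of divisors above $l$. This space is nonzero, because $w$ splits completely in $E_1$. Let $Y\subset Z_1\oplus Z_2$ consist of the pairs with the same divisor. Then
\[m=\dim Y=\dim Z_1+\dim Y_2>d.\]
Map $Y$ to $V\otimes\cL$ by $(z_1,z_2)\mapsto\log z_1-\log z_2$. By \eqref{diff}, the image lies in $eW(E_1)$, which has dimension at most $d/2$.

Suppose that $V_1$ and $V_2$ have no common constituent. Let $V''$ be a quotient of $V$ of dimension $d''$, with dual $A\subset V^*$. If $(z_1,z_2)$ maps to zero in $V''\otimes\cL$, then $z_1(\lambda)=z_2(\lambda)$ for all $\lambda\in A$. The two sides lie in different isotypic components of $\cU$, so both vanish. Thus $z_i$ kills the subrepresentation of $V_i^*$ generated by $A$, which has dimension at least $d''$. As $V_1$ is isotypic, $z_1$ lies in a subspace of dimension at most $(1-d''/d)\dim Z_1$. If $z_1=0$, then $z_2\in Y_2$, and $z_2$ lies likewise in a subspace of dimension at most $(1-d''/d)\dim Y_2$. Therefore the image of $Y$ in $V''\otimes\cL$ has dimension at least $md''/d$. By Theorem \ref{wm} with $\mu=m/d>1$, the image of $Y$ spans a space of dimension greater than $d/2$. This is a contradiction.

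So $V_1$ and $V_2$ have a common constituent. Restricting to $G_M$, we find $g\in G(M/\bQ)$ and $a\in\bZ_p^\times$ with $\psi_2\equiv a\,g\psi_1\pmod{p^k}$. Letting $k\to\infty$ proves the claim, by compactness.

\medskip
By Lemma \ref{codim}, the $\psi\in H'$ for which $\psi$ or $\sigma_*\psi$ is not primitive lie in finitely many proper subspaces of $H'$. By the claim, these subspaces and the Zariski closed sets $\{\psi\mid\sigma_*\psi\wedge g\psi=0\}$ cover $H'$. So one of the latter sets is all of $H'$. Two injective linear maps which are pointwise proportional are proportional. Hence $\sigma_*=a\,g$ on $H'$ for some $g$ and some $a\in\bQ_p^\times$. Comparing the stabilizers of primitive elements, we get $gL_1=L_2$.

Let $\gamma\in G(L_1/K_1)$. Since $\sigma_*\gamma=\sigma(\gamma)\sigma_*$, the automorphism $\gamma^{-1}g^{-1}\sigma(\gamma)g$ of $L_1$ acts trivially on $H'\cap\gamma^{-1}H'$. This subspace has codimension at most $2<n/4$, so the automorphism is trivial by Lemma \ref{codim}. Thus $g:L_1\isom L_2$ is $\sigma$-equivariant.

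The $\sigma$-equivariant isomorphisms $L_1\isom L_2$ therefore form a projective system of nonempty finite sets. Any element of its limit is the required isomorphism.
\end{proof}

\section{Split primes and pro-$p$ extensions}

In this section, we replace condition (a) of Theorem \ref{lg} by a condition on finitely many auxiliary primes. The bound in the following proposition does not depend on $L_1$.

\begin{prop}\label{split}
For $i=1,2$, let $N_i/K_i$ be $p$-saturated. Let $\sigma:G(N_1/K_1)\isom G(N_2/K_2)$, let $L_i/K_i$ be corresponding finite Galois subextensions with $L_1$ totally imaginary, and let $T\not\ni p$ be a finite set of prime numbers. Assume the following:
\begin{itemize}
\item[(a)] $\sigma$ is good at every $l\in T$, and every $l\in T$ splits completely in $L_1$.
\item[(b)] $\#T>(24[K_1:\bQ])^2$.
\end{itemize}
Then there is a $\sigma$-equivariant isomorphism $L_1\isom L_2$.
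\end{prop}
\begin{proof}
By (a), the primes in $T$ also split completely in $L_2$, and $L_1$, $L_2$ have the same degree $n$. Set $\mu=\sqrt{\#T}$, $I_i=I(L_i)$ and $V=\bQ^{I_1}\oplus\bQ^{I_2}$. Let $Y\subset(V\otimes\cU)^{G_\bQ}$ be the space of pairs of $T$-units, tensored with $\bQ$, having the same divisor. By \eqref{rec}, $\log Y$ lies in
\[\cG=\{(y_1,y_2)\in V\otimes\bC_p\mid\langle\psi,y_1\rangle=\langle\sigma_*\psi,y_2\rangle\text{ for all }\psi\in H(L_1)\}.\]

For a subspace $Z\subset V$, set $Y_Z=Y\cap(Z\otimes\cU)$. Choose $Z$ maximizing $\dim Y_Z-\mu\dim Z$. Then $Z$ is the smallest subspace with $Y_Z\subset Z\otimes\cU$, so it is $G_\bQ$-stable. Comparison with $V$ gives $\dim Y/Y_Z\leq2\mu n$. Comparison with the subspaces of $Z$ shows that Theorem \ref{wm} applies to $Y_Z\to Z\otimes\cL$. Hence $\cG\cap Z_{\bC_p}$ has codimension at most $2n/\mu$ in $Z_{\bC_p}$.

Set $Z_0=Z\cap\bQ^{I_1}$. Then $\cG\cap Z_{0,\bC_p}=W(L_1)\cap Z_{0,\bC_p}$ has codimension at most $2n/\mu$ in $Z_{0,\bC_p}$. Since $Z_0$ has a $G_\bQ$-stable complement in $\bQ^{I_1}$, this intersection is spanned by the logarithms of $(Z_0\otimes\cU_0)^{G_\bQ}$. By the unit theorem, its dimension is at most that of the fixed space in $Z_0$ of a complex conjugation $c$. Thus
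\begin{equation}\label{odd}
\dim(1-c)Z_0\leq2n/\mu.
\end{equation}

The space $Y$ surjects onto the direct sum over $l\in T$ of the spaces of divisors above $l$. So, for some $l\in T$, the image of $Y_Z$ in the divisors above $l$ has codimension at most $2\mu n/\#T=2n/\mu$. Fix a valuation $v$ of $\overline\bQ$ above $l$. It identifies $I_i$ with the set of primes of $L_i$ above $l$. So (a) gives a bijection $\beta:I_2\to I_1$ compatible with the actions of $G(L_i/K_i)$. Applying $v:\cU\to\bQ$ to $Y_Z$, we see that $(\beta D,D)\in Z$ for all $D$ in a subspace of $\bQ^{I_2}$ of codimension at most $2n/\mu$.

Let $g\in G_\bQ$. Since $Z$ is $G_\bQ$-stable, the same holds for $\beta'=g\beta g^{-1}$. So $\beta-\beta'$ maps a subspace of codimension at most $4n/\mu$ into $Z_0$. By \eqref{odd},
\[\rank\,(1-c)(\beta-\beta')\leq6n/\mu.\]
Suppose $\beta\neq\beta'$. They then differ on a whole orbit of $G(L_2/K_2)$, which has $n/[K_1:\bQ]$ elements. As $c$ has no fixed point on $I_1$, the corresponding columns of $(1-c)(\beta-\beta')$ are nonzero. Each row has at most $4$ nonzero entries, so the rank is at least $n/(4[K_1:\bQ])$. This contradicts (b).

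Hence $\beta$ is $G_\bQ$-equivariant, and it comes from the required isomorphism.
\end{proof}

\begin{definition}\label{large}
Let $K$ be a number field, $p$ an odd prime and $k=K(\mu_p)$. A set $P\ni p$ of prime numbers is large for $(K,p)$ if there is a pro-$p$ extension $M/k$, unramified outside $P$, with the following properties:
\begin{itemize}
\item[(a)] More than $(24[k:\bQ])^2$ primes of $P$ split completely in $M/\bQ$.
\item[(b)] For each prime $v$ of $M$ above $p$, $M_v$ is the maximal pro-$p$ extension of $k_v$.
\item[(c)] Distinct primes of $M$ above $p$ have distinct decomposition groups in $G(M/k)$.
\end{itemize}
\end{definition}

Any set containing a large set is large.

\begin{lem}\label{exist}
For every prime number $q\neq p$, there is a finite set $P\not\ni q$ which is large for $(K,p)$.
\end{lem}
\begin{proof}
Choose a finite set $T\not\ni q$ of more than $(24[k:\bQ])^2$ primes which split completely in $k$. By Kummer theory and weak approximation, there is a finite abelian extension of $k$ of exponent $p$, split above $T$ and $q$, into whose Galois group $\prod_{v|p}G_{k_v}^{\rm ab}/p$ injects. Let $S$ be its set of ramified primes.

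By \cite{Sch}, Theorem 1.1, we can enlarge $S$ to a finite set, still avoiding $T$ and $q$, so that the following holds. The maximal pro-$p$ extension $M/k$ unramified outside $S$ and split above $T$ has Galois group of cohomological dimension $2$, and realizes the maximal local pro-$p$ extension at each prime of $S$.

It remains to check (c). Suppose that two primes above $p$ have the same decomposition group $D$. By the injectivity above, they lie over the same prime of $k$. So they differ by an element $\gamma$ normalizing $D$. Let $D'$ be the group generated by $D$ and $\gamma$. The group $D$ is a Demu\v{s}kin group of rank $d>2$. If $D'/D$ were infinite, $D'$ would have cohomological dimension $3$. So $D$ is open in the torsion-free group $D'$, which is then a Demu\v{s}kin group of a rank $d'$ with $d-2=(D':D)(d'-2)$. As $D^{\rm ab}/p$ injects into $D'^{\rm ab}/p$, we have $d'\geq d$. Thus $D'=D$, and the two primes coincide.
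\end{proof}

\begin{prop}\label{prop-p}
For $i=1,2$, let $\Omega_i/K_i$ be $p$-saturated, and let $\sigma:G(\Omega_1/K_1)\isom G(\Omega_2/K_2)$. Let $P$ be large for $(K_1,p)$. Assume that $\sigma$ is good at all primes of $P$, and that $\Omega_1$ contains every extension of $K_1$ unramified outside $P$ and $\infty$. Let $N_1$ be the maximal pro-$p$ extension of $k_1=K_1(\mu_p)$ in $\Omega_1$. Then there is a unique $\sigma$-equivariant isomorphism $N_1\isom N_2$.
\end{prop}
\begin{proof}
Take $M_1\subset N_1$ as in Definition \ref{large}. Applying Proposition \ref{split} over $k_i$ and passing to the limit, we obtain an isomorphism $\tau_0:M_1\isom M_2$ equivariant for $G(M_1/k_1)$.

Let $v$ be a prime of $N_1$ above $p$, and $v'$ the corresponding prime of $N_2$. The primes $\tau_0(v|_{M_1})$ and $v'|_{M_2}$ have the same decomposition group, so they are equal by (c). By (b), the decomposition group $D_v\subset G(N_1/k_1)$ injects into $G(M_1/k_1)$. Hence $D_{v'}$ injects into $G(M_2/k_2)$. So $\tau_0$ gives a $D_v$-equivariant isomorphism
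\[N_{1,v}=M_{1,v}\isom M_{2,v'}=N_{2,v'}.\]
The algebra $N_i\otimes\bQ_p$ is the product of the algebras induced from these completions, one for each prime of $k_i$ above $p$. Therefore Theorem \ref{lg} applies to the $p$-saturated extensions $N_i/k_i$, and gives a unique $\tau:N_1\isom N_2$ equivariant for $G(N_1/k_1)$. For $\gamma\in G(N_1/K_1)$, the isomorphism $\sigma(\gamma)^{-1}\tau\gamma$ has the same property, so it equals $\tau$.
\end{proof}

\section{Recovering the constants and the local correspondence}

For an arithmetic scheme $X$, let $S_X$ be the set of primes of $K_X$ which are not in the image of $X\to\Spec\mathcal O_{K_X}$.

\begin{lem}\label{omega}
We have $\Omega_X=K'_{S_X}$ for every sufficiently large finite subextension $K'$ of $\Omega_X/K_X$. If $l\in P_X$, then $\Omega_X$ is $l$-saturated and contains $\mu_{l^\infty}$. If $l\notin P_X$, then $\Omega_X$ does not contain the cyclotomic $\bZ_l$-extension of $K_X$.
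\end{lem}
\begin{proof}
For $\q\notin S_X$, the ramification index of $\q$ in $\Omega_X$ divides the multiplicity of any component of the fibre of $X$ over $\q$. So it is finite, and it is $1$ for almost all $\q$. Hence $\Omega_X\subset K'_{S_X}$ for large $K'$. The reverse inclusion holds because the covering of $X$ defined by $K'$ maps to $\Spec\mathcal O_{K',S_X}$. The other assertions follow.
\end{proof}

\begin{prop}\label{delta}
Assume $P_X\neq\emptyset$. Then $\Delta_X$ consists of the elements of $\Pi_X$ which act trivially on $\Hom(\Pi',\bQ_l)$ for all open normal subgroups $\Pi'$ and all prime numbers $l$.
\end{prop}
\begin{proof}
Let $X'$ be the covering defined by $\Pi'$, and $Y$ the smooth locus of its generic fibre. Then $\Pi_Y$ surjects onto $\Pi'$. The geometric $H^1$ of $Y$ has weights $1$ and $2$, so it has no Galois invariants. Thus every homomorphism $\Pi'\to\bQ_l$ factors through $G_{X'}$, and $\Delta_X$ acts trivially. For $l\in P_X$ we get $\Hom(\Pi',\bQ_l)=\Hom(G_{K_{X'}},\bQ_l)$, and the converse follows from Lemma \ref{faithful}.
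\end{proof}

In the rest of this section, let $X_1,X_2$ be arithmetic schemes with $P_{X_i}\neq\emptyset$, and $\sigma:\Pi_{X_1}\isom\Pi_{X_2}$. By Proposition \ref{delta}, $\sigma$ induces $\overline\sigma:G_{X_1}\isom G_{X_2}$. We write $\chi_{i,l}$ for the $l$-adic cyclotomic character of $K_{X_i}$.

\begin{prop}\label{loc}
Let $P\subset P_{X_1}\cap P_{X_2}$ with $\#P\geq2$. Assume that $\chi_{2,l}\circ\overline\sigma=\chi_{1,l}$ on an open subgroup, for some $l\in P$. Then, for all $p\in P$, $\overline\sigma$ is good at $p$, and the completions of $\Omega_{X_i}$ above $p$ are algebraically closed.
\end{prop}
\begin{proof}
The last assertion follows from \cite{CC}, Th\'eor\`eme 5.1. Choose corresponding finite Galois subextensions $K'_i$ as in Lemma \ref{omega}. We use the following result of Ivanov. When two primes are invertible, distinct nonarchimedean primes of $K_S$ above $S$ have distinct decomposition groups, and an isomorphism of such groups $G_{K,S}$ which preserves the $l$-adic cyclotomic character on an open subgroup preserves the set of these decomposition groups (\cite{Iv1}, \S1 and Corollary 2.7; for infinite $S$, see \cite{Shi1}, \S2).

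Applied over $K'_i$, this gives a bijection $v\mapsto v'$ of primes. It is $\overline\sigma$-equivariant, since the $K_i'$ are Galois. If $v$ lies above $p\in P$, its decomposition group has a quotient $\bZ_p^2$, so $v'$ lies above $p$, and conversely. Finally, an isomorphism between absolute Galois groups of $p$-adic fields preserves degrees and Frobenius lifts (cf. \cite{Shi1}, \S2).
\end{proof}

\begin{prop}\label{cyc}
Assume that some connected finite \'etale covering of $X_1$ carries a nonconstant function $t$ such that $t$ and $1-t$ are units. Then $P_{X_1}\subset P_{X_2}$, and for each $l\in P_{X_1}$ we have $\chi_{2,l}\circ\overline\sigma=\chi_{1,l}$ on an open subgroup.
\end{prop}
\begin{proof}
Passing to corresponding coverings, we may assume that $t$ and $1-t$ have $l^2$-th roots on $X_1$. Then $X_1$ has a nonconstant map to the Fermat curve of degree $l^2$. Its Jacobian $J$ is an abelian scheme over $\bZ[1/l]$, of dimension $g>0$. So the representation $H=(\Delta_{X_1}^{\rm ab})^{(l)}\otimes\bQ_l$ has the quotients $V_l(J)$ and $\bQ_l(1)$, the latter by the Kummer theory of $t$.

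Through $\sigma$, $H$ is also a quotient of the geometric $H_1$ of a smooth variety over $K_{X_2}$. So each of its constituents, as a representation of the absolute Galois group of $K_{X_2}$, is pure of weight $-1$ or $-2$. On those of weight $-2$, an open subgroup acts by $\chi_{2,l}$. Now $\chi_{1,l}^g=\det V_l(J)$ has weight at most $-2g$ for this action. Hence the constituent $\chi_{1,l}\circ\overline\sigma^{-1}$ has weight $-2$, and it equals $\chi_{2,l}$ up to a character of finite order. In particular, $\Omega_{X_2}$ contains the cyclotomic $\bZ_l$-extension, and $l\in P_{X_2}$ by Lemma \ref{omega}.
\end{proof}

\section{Hyperbolic curves and polycurves}

Let $B$ be a regular arithmetic scheme with $P_B\neq\emptyset$, and $X/B$ a hyperbolic curve. We use the following known results.
\begin{itemize}
\item[(C1)] Every connected finite \'etale covering of $X$ is a hyperbolic curve over a finite \'etale covering of $B$. The fundamental group of the geometric generic fibre surjects onto $\Delta_{X/B}$. This map is an isomorphism on maximal pro-$\Sigma$ quotients if $\Sigma\subset P_B$. (\cite{SGA}, XIII; \cite{St}, \S2.)

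\item[(C2)] If $X'/B$ is another hyperbolic curve, every isomorphism $\Pi_X\isom\Pi_{X'}$ over $\Pi_B$ is induced, up to conjugation by $\Delta_{X'/B}$, by a $B$-isomorphism $X\isom X'$. (\cite{SY}, \S1.1, based on \cite{Mo}.)

\item[(C3)] Let $k$ be finitely generated over $\bQ$, $Y$ a smooth geometrically connected variety and $C$ a hyperbolic curve over $k$. Dominant morphisms $Y\to C$ correspond bijectively to open homomorphisms over $G_k$ of geometrically pro-$p$ fundamental groups, up to geometric conjugation. (\cite{Mo}, Theorem A.)

\item[(C4)] Let $\Sigma\ni p$ be a set of at least two primes. Every outer isomorphism between the geometrically pro-$\Sigma$ fundamental groups of hyperbolic curves over finite extensions of $\bQ_p$ is induced by an isomorphism of schemes. (\cite{MTs}, Theorem 3.12.)
\end{itemize}

\begin{lem}\label{elastic}
Set $b=b(X/B)$. The minimal number of generators of $\Delta=\Delta_{X/B}$ is $b$. A closed normal subgroup of $\Delta$ generated by fewer than $b$ elements is trivial.
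\end{lem}
\begin{proof}
The first assertion follows from (C1). Let $M\neq1$ be a closed normal subgroup with at most $b-1$ generators. Take $l\in P_B$ and an open normal subgroup $\Delta'\not\supset M$, of index $n$. By (C1), $\Delta'^{(l)}$ is the pro-$l$ fundamental group of a hyperbolic curve with first Betti number $b'\geq n(b-2)+2$.

The group $\Delta/\Delta'$ acts faithfully on the $H_1$ of this curve. So $M\cap\Delta'\supset[M,\Delta']$ has nontrivial image in $\Delta'^{(l)}$. This image is finitely generated and normal, hence open (\cite{MTa}, Theorem 1.5), and it needs at least $b'$ generators. But $M\cap\Delta'$ has at most $n(b-2)+1$ generators, by Schreier's formula.
\end{proof}

\begin{prop}\label{tower}
For $i=1,2$, let $X_i=X_i^{d_i}\to\dots\to X_i^0=\Spec\mathcal O_{K_i,S_i}$ be a tower of strictly decreasing type with $P_{X_i}\neq\emptyset$. Let $\sigma:\Pi_{X_1}\isom\Pi_{X_2}$. Then $d_1=d_2$, and $\sigma$ induces $\Pi_{X_1^j}\isom\Pi_{X_2^j}$ for all $j$.
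\end{prop}
\begin{proof}
Set $N_i^j=\Ker(\Pi_{X_i}\to\Pi_{X_i^j})$ and $b_i^j=b(X_i^j/X_i^{j-1})$. We have $N_i^0=\Delta_{X_i}$, so $\sigma(N_1^0)=N_2^0$ by Proposition \ref{delta}.

Suppose $\sigma(N_1^{j-1})=N_2^{j-1}\neq1$. By symmetry, assume $b_1^j\leq b_2^j$. For $k>j$, the group $N_1^{k-1}/N_1^k$ has $b_1^k<b_2^j$ generators. By Lemma \ref{elastic}, the groups $N_1^{d_1}\subset\dots\subset N_1^j$ successively have trivial image in $N_2^{j-1}/N_2^j$. So $N_1^{j-1}/N_1^j$ surjects onto $N_2^{j-1}/N_2^j$, and $b_1^j=b_2^j$. The same argument now applies to $\sigma^{-1}$, whence $\sigma(N_1^j)=N_2^j$. Finally, $N_i^j=1$ exactly when $j=d_i$.
\end{proof}

\begin{prop}\label{curve}
For $i=1,2$, let $X_i$ be a hyperbolic curve over $\mathcal O_{K_i,S_i}$, with $\#P_{X_1}\geq2$ and $P_{X_2}\neq\emptyset$. Let $\sigma:\Pi_{X_1}\isom\Pi_{X_2}$. Then there is a $\overline\sigma$-equivariant isomorphism $K_{1,S_1}\isom K_{2,S_2}$, and it maps $\mathcal O_{K_1,S_1}$ onto $\mathcal O_{K_2,S_2}$.
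\end{prop}
\begin{proof}
By Lemma \ref{elastic}, corresponding coverings of $X_1$ and $X_2$ have the same invariant $b$. For a curve of genus $g$, the determinant of the $l$-adic $H_1$ is, up to finite order, the $m$-th power of the cyclotomic character, where $m=b-g>0$. It is therefore ramified at every prime above $l$. With (C1), this shows that $(\Delta_{X_i}^{\rm ab})^{(l)}$ has rank $b$ if and only if $l\in P_{X_i}$. Hence $P_{X_1}=P_{X_2}$. Call this set $P$.

For $l\in P$ and corresponding coverings with invariants $m_1$ and $m_2$, we have $\chi_{1,l}^{m_1}=(\chi_{2,l}\circ\overline\sigma)^{m_2}$ on an open subgroup. So $m_1/m_2$ does not depend on the coverings. On both sides, the infimum of $m_i/b$ over all coverings is $1/2$, as one sees from coverings of $l$-power degree which are highly ramified at all cusps. Hence $m_1=m_2$, and Proposition \ref{loc} applies.

Take distinct $p,l\in P$ and set $\Sigma=\{p,l\}$. Let $v,v'$ be corresponding primes above $p$. By (C1) and Proposition \ref{loc}, the inverse image of the decomposition group $D_v$ in $\Pi_{X_1}/\Ker(\Delta_{X_1}\to\Delta_{X_1}^\Sigma)$ is the geometrically pro-$\Sigma$ fundamental group of $X_1\otimes K_{1,v}$. The same holds for $v'$. By (C4), $D_v\isom D_{v'}$ is induced by an isomorphism $\overline{K_{1,v}}\isom\overline{K_{2,v'}}$ which carries $K_{1,v}$ onto $K_{2,v'}$, and is therefore $\bQ_p$-linear. Inducing from the decomposition groups, we obtain condition (a) of Theorem \ref{lg}. Condition (b) holds at $l$.

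Theorem \ref{lg} now gives the isomorphism, which maps $K_1$ onto $K_2$. It maps $S_1$ onto $S_2$, because a nonarchimedean prime lies in $S_i$ exactly when it ramifies in $K_{i,S_i}$. Indeed, this field contains the $p$-power roots of all $S_i$-units.
\end{proof}

\section{Affine schemes determined by their units}

In this section, let $p$ be an odd prime and $U$ an affine arithmetic scheme of finite type over $\bZ[1/p]$. We set
\[K=K_U,\qquad L=K(\mu_{p^\infty}),\qquad A=\mathcal O(U)\otimes_{\mathcal O_K}\mathcal O_L.\]
Then $A$ is a normal domain with $A^{G(L/K)}=\mathcal O(U)$. The elements of $A\cap L$ are called constants. Let $\mu'$ be the finite group of roots of unity in $L$ of order prime to $p$.

\begin{definition}
A pencil is a pair $(x,\Lambda)$, where $x\in A$ is nonconstant and $\Lambda$ is a finite set of at least two constants, such that $x-\lambda$ and $\lambda-\nu$ are units for all distinct $\lambda,\nu\in\Lambda$. We then call $x$ a pencil function.

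Let $F$ be a field in which $L$ is algebraically closed, and $H$ an abelian group containing $F^\times/\mu'$. A homomorphism $\theta:A^\times\to H$ is admissible if it fixes the constant units and if, for every pencil $(x,\Lambda)$, there is $x'\in F\setminus L$ with
\[\theta(x-\lambda)=x'-\lambda\qquad\text{for all }\lambda\in\Lambda.\]
\end{definition}

Two of these equations determine $x'$ among all elements of $F$. Indeed, if $x''-\lambda=\zeta(x'-\lambda)$ and $x''-\nu=\zeta'(x'-\nu)$ with $\zeta,\zeta'\in\mu'$, then $\zeta=\zeta'$ because $x'\notin L$, and then $\zeta=1$.

\begin{definition}\label{rigid}
We say that $U$ is $p$-rigid if the following conditions hold:
\begin{itemize}
\item[(a)] The ring $A$ is generated by constants and pencil functions.
\item[(b)] For every admissible $\theta$, there is a ring homomorphism $h:A\to F$ which fixes the constants and induces $\theta$ on $A^\times$.
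\end{itemize}
\end{definition}

Such an $h$ sends each pencil function $x$ to $x'$, so it is unique.

\begin{prop}\label{nbd}
Let $X$ be an arithmetic scheme of finite type over $\bZ[1/p]$ with $\dim X\geq2$. Every closed point $\xi$ of $X$ has a $p$-rigid affine open neighbourhood.
\end{prop}
\begin{proof}
Let $\q$ be the prime of $K$ below $\xi$, and $q$ its characteristic. There are finitely many primes of $L$ above $\q$, and their residue fields are infinite. To invert an element defined over $L$ will mean to invert the product of its conjugates.

\emph{Step 1: a first neighbourhood.}
Start from an affine neighbourhood in which every component of the fibre over $q$ contains $\xi$. For each nonconstant $x$ in a finite set of generators of its ring, choose $\lambda,\nu\in\mathcal O_L$ such that $x-\lambda$, $x-\nu$ and $\lambda-\nu$ do not vanish above $\xi$, and invert these elements. Call the result $U_0$, with ring $A_0$ over $\mathcal O_L$. Conjugates of pencils are pencils, and $(1/(x-\lambda),\{0,1/(\nu-\lambda)\})$ is a pencil. So $U_0$ satisfies (a).

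Set $R=A_0\otimes\bZ_{(q)}$. The group $R^\times$ is finitely generated modulo constants. Choose nonconstant generators $x_1,\dots,x_r$. They generate the $L$-algebra $A_0\otimes\bQ$. Extend them to a sequence $x_1,\dots,x_m$ in $R$, in which each further term is a constant, or the sum or difference of two earlier terms, or $s(x)=x^2+x$ for an earlier term $x$. Each term is thus given by a specified polynomial in $x_1,\dots,x_r$. Since $2xy=s(x+y)-s(x)-s(y)$, we can arrange that these polynomials include generators of the ideal of relations among $x_1,\dots,x_r$ over $L$.

\emph{Step 2: the divisors to be removed.}
To each nonconstant term $x$ we attach a finite set $\Lambda_x$ of polynomials in independent parameters. For $x_1,\dots,x_r$, we put into $\Lambda_x$ the element $0$ and a new parameter. Each step of the sequence which involves a nonconstant term is a relation of one of the following forms, with $x,y,z$ nonconstant terms. For each such step we use new parameters.
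\begin{itemize}
\item[(1)] $y=\pm x+\beta$, with $\beta$ constant. For $a=1,2$, put $\lambda_a$ into $\Lambda_x$ and $\pm\lambda_a+\beta$ into $\Lambda_y$.
\item[(2)] $y=s(x)$. For $a=1,2$, put $\lambda_a$ and $-1-\lambda_a$ into $\Lambda_x$, and $s(\lambda_a)$ into $\Lambda_y$.
\item[(3)] $z=x+y$. For $0\leq a\leq(\#\mu')^2$, put $\lambda_a$ into $\Lambda_x$, $\nu_a$ into $\Lambda_y$ and $\lambda_a+\nu_a$ into $\Lambda_z$.
\end{itemize}
We give the parameters values in $L$, integral above $\q$, subject to the following conditions.
\begin{itemize}
\item[(i)] The differences of distinct members of each $\Lambda_x$ are units above $\q$, and $x-\lambda$ does not vanish above $\xi$ for $\lambda\in\Lambda_x$.
\item[(ii)] If $\lambda\in\Lambda_x$ has degree $1$ in the parameters, then $x-\lambda$ is a prime element of $A_0\otimes\bQ$.
\item[(iii)] In (3), $(1-\zeta)(\lambda_a-\lambda_b)+(1-\zeta')(\nu_a-\nu_b)\neq0$ whenever $a\neq b$ and $\zeta,\zeta'\in\mu'$ are not both $1$.
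\end{itemize}
This is possible. Condition (i) asks that finitely many nonzero polynomials over the residue fields do not vanish. For a large finite subextension $L_0$ of $L/K$, it therefore holds on a nonempty set of $L_0$-points which is open for the primes above $\q$. Conditions (ii) and (iii) hold on a Hilbert set over $L$, since the generic fibre of $x$ is integral. As $G(L/L_0)$ is finitely generated, this set contains a Hilbert set over $L_0$ (\cite{FJ}, Proposition 16.11.1). Hilbert sets over $L_0$ satisfy weak approximation \cite{Ek}.

Let $U$ be obtained from $U_0$ by inverting finitely many prime numbers other than $q$, and then all the $x-\lambda$, so that every $(x,\Lambda_x)$ is a pencil. Then $\xi\in U$, and $U$ satisfies (a).

The group $A^\times$ is generated by $A^\times\cap R^\times$ and the conjugates of the $x-\lambda$. To see this, note that in (2) we have
\begin{equation}\label{factor}
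y-s(\lambda_a)=(x-\lambda_a)(x+1+\lambda_a).
\end{equation}
So, by (ii), a unit of $A$ becomes a unit of $A_0\otimes\bQ$ after division by a monomial in those conjugates. It is then a unit of $R$, since every component of the fibre of $U_0$ over $q$ meets $U$.

\emph{Step 3: verification of (b).}
Let $\theta$ be admissible. Each pencil $(x,\Lambda_x)$ gives an element $x'$. For a constant $x$, set $x'=x$. We show that $x\mapsto x'$ respects each step of the sequence. For (1) and (2), this follows from the uniqueness of $y'$, using \eqref{factor} for (2).

For (3), set $t=(x-\lambda_a)/(z-\lambda_a-\nu_a)$. Both $t$ and $1-t$ are units. So either $t$ is constant or $(t,\{0,1\})$ is a pencil. In both cases there is $t'\in F$ with $\theta(t)=t'$ and $\theta(1-t)=1-t'$. This gives $\zeta_a,\zeta'_a\in\mu'$ with
\[z'-\zeta_ax'-\zeta'_ay'=(1-\zeta_a)\lambda_a+(1-\zeta'_a)\nu_a.\]
Two values of $a$ give the same pair $(\zeta_a,\zeta'_a)$. By (iii), this pair is $(1,1)$. Hence $z'=x'+y'$.

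It follows that $x_j\mapsto x_j'$ defines a homomorphism of $L$-algebras $h:A_0\otimes\bQ\to F$. It agrees with $\theta$ on all the $x-\lambda$. Since these include $x_1,\dots,x_r$, it agrees with $\theta$ on $A^\times\cap R^\times$. Each conjugate of our construction gives a homomorphism in the same way. All these homomorphisms induce $\theta$ on $A_0^\times$, so they coincide, because $U_0$ satisfies (a). Thus $h$ agrees with $\theta$ on the conjugates of the $x-\lambda$ as well. Therefore $h$ extends to $A$ and induces $\theta$ on $A^\times$.
\end{proof}

\section{Main results}

\begin{theorem}\label{A}
For $i=1,2$, let $K_i$ be a number field, $S_i$ a finite or infinite set of primes of $K_i$, and $X_i$ a scheme over $\mathcal O_{K_i,S_i}$. Assume the following:
\begin{itemize}
\item[(a)] $X_i$ is a hyperbolic curve, or more generally a hyperbolic polycurve of strictly decreasing type, over $\mathcal O_{K_i,S_i}$, for $i=1,2$.
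\item[(b)] At least two prime numbers are invertible in $\mathcal O_{K_1,S_1}$, and at least one in $\mathcal O_{K_2,S_2}$.
\end{itemize}
Then the natural map
\[\Isom(X_1,X_2)\to\Isom(\Pi_{X_1},\Pi_{X_2})/\Inn(\Pi_{X_2})\]
is bijective.
\end{theorem}
\begin{proof}
Let $\sigma:\Pi_{X_1}\isom\Pi_{X_2}$. By Proposition \ref{tower}, it induces isomorphisms $\sigma^j:\Pi_{X_1^j}\isom\Pi_{X_2^j}$. By Proposition \ref{curve} applied to $\sigma^1$, the isomorphism $\sigma^0$ comes from an isomorphism $X_1^0\isom X_2^0$. By (C2) and induction on $j$, each $\sigma^j$ comes from an isomorphism $X_1^j\isom X_2^j$. This proves surjectivity.

For injectivity, let $f$ be an automorphism of $X=X_1$ which induces an inner automorphism of $\Pi_X$. It has a lift $\tilde f$ to the universal covering which commutes with $\Pi_X$. We show by induction that $\tilde f$ lies over the identity of the universal covering of $X^j$. For $j=0$, this is Lemma \ref{faithful}.

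Assume it for $j-1$. Let $\pi:X\to X^j$ be the projection, and $p\in P_X$. Over the function field of $X^{j-1}$, the morphisms $\pi$ and $\pi\circ f$ induce the same homomorphism of geometrically pro-$p$ fundamental groups, by (C1). So $\pi\circ f=\pi$ by (C3). Then $\tilde f$ acts on the universal covering of $X^j$ by a central element of $\Delta_{X^j/X^{j-1}}$, which is trivial by Lemma \ref{elastic}. At the top of the tower we get $f=1$.
\end{proof}

For example, if $N$ has at least two prime factors, then the outer automorphism group of $\pi_1(\mathbb P^1_{\bZ[1/N]}\setminus\{0,1,\infty\})$ is the symmetric group on three letters. We also obtain a version with finite ramification of Pop's theorem \cite{Po} that a finitely generated field of characteristic zero is determined by its absolute Galois group.

\begin{cor}
Let $X$ be an arithmetic scheme of finite type over $\bZ$ with $\dim X\geq2$. Every smooth point of $X\otimes\bQ$ has a fundamental system of open neighbourhoods in $X$ to which Theorem \ref{A} applies. In particular, every finitely generated transcendental extension of $\bQ$ is the function field of such a scheme.
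\end{cor}
\begin{proof}
A smooth geometrically connected variety of positive dimension over a number field has a basis of open subschemes which are hyperbolic polycurves of strictly decreasing type \cite{Ho}. Each of these spreads out to such a polycurve, open in $X$, after finitely many primes are inverted.
\end{proof}

\begin{definition}
An affine arithmetic scheme $U$ of finite type over $\bZ$, with $\dim U\geq2$, is small if $P_U$ contains an odd prime and if, for the least such prime $p$, $U$ is $p$-rigid and $P_U$ is large for $(K_U,p)$.
\end{definition}

\begin{theorem}\label{B}
The following hold for arithmetic schemes of finite type over $\bZ$.
\begin{itemize}
\item[(i)] If $\dim X\geq2$, the small open subschemes of $X$ form a basis of its topology.
\item[(ii)] Let $U$ be small and $P_V\neq\emptyset$. Every outer isomorphism $\sigma:\Pi_V\isom\Pi_U$ determines a morphism $r(\sigma):V\to U$. If $\sigma$ is induced by a morphism $f$, then $r(\sigma)=f$.
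\item[(iii)] If $V$ is also small, then $r(\sigma)$ is an isomorphism. The map $r$ is then a retraction of
\[\Isom(V,U)\to\Isom(\Pi_V,\Pi_U)/\Inn(\Pi_U),\]
compatible with composition. In particular, $\Pi_V\simeq\Pi_U$ if and only if $V\simeq U$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Every point of an open subscheme specializes to a closed point of it. So it suffices to find a small neighbourhood of a closed point $\xi$ in an arbitrary $X$. Let $q$ be the characteristic of $\xi$. Take $p=3$ if $q\neq3$, and $p=5$ otherwise. Invert the primes of a set given by Lemma \ref{exist}, and then apply Proposition \ref{nbd}.

(ii) Fix an isomorphism representing $\sigma$, and use the notation of \S5 for $U$. A pencil gives a function $t$ as in Proposition \ref{cyc}. By Propositions \ref{delta}, \ref{cyc} and \ref{loc}, we have $\sigma(\Delta_V)=\Delta_U$ and $P_U\subset P_V$, and $\overline\sigma$ is good at all primes of $P_U$. Let $N$ be the maximal pro-$p$ extension of $K(\mu_p)$ in $\Omega_U$. By Proposition \ref{prop-p}, there is a unique equivariant isomorphism $\tau$ from $N$ onto the corresponding subfield of $\Omega_V$. We identify these fields by $\tau$. Then $K_V=K$, and $\sigma$ lies over the identity of $G(N/K)$.

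For $k\geq1$, let $U_k$ and $V_k$ be the coverings defined by $L_k=K(\mu_{p^k})$. Let $F_k$ be the function field of $V_k$, and $F=\bigcup_kF_k$. Write $\kappa$ for Kummer classes, and define
\[\theta:A^\times\overset\kappa\longrightarrow\varinjlim_kH^1(\Pi_{U_k},\bZ_p(1))\overset{\sigma^*}\longrightarrow\varinjlim_kH^1(\Pi_{V_k},\bZ_p(1))\subset\varinjlim_kH^1(G_{F_k},\bZ_p(1)).\]
The last group contains $F^\times/\mu'$, since the $F_k$ are finitely generated fields. The map $\theta$ fixes the constant units, because their $p$-power roots lie in $N$.

We show that $\theta$ is admissible. A pencil $(x,\Lambda)$ defines, for large $k$, a dominant morphism from $U_k$ to the hyperbolic curve $C=\mathbb A^1\setminus\Lambda$ over $\mathcal O_{L_k,S}$, where $S=S_U$. Let $\Delta$ be the geometric pro-$p$ fundamental group of $C$. It has trivial centre. The Galois action on $\Delta^{\rm ab}/p$ is trivial, so the outer action on $\Delta$ factors through $G_{L_k,S}^{(p)}$. By (C1),
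\[\Pi_C^{(p)}=\Aut(\Delta)\times_{\Out(\Delta)}G_{L_k,S}^{(p)},\]
and the pullback of this group to $G_{L_k}$ is the geometrically pro-$p$ fundamental group of $C\otimes L_k$.

Let $Y$ be the smooth locus of the generic fibre of $V_k$. The composite
\[\Pi_Y\to\Pi_{V_k}\overset\sigma\to\Pi_{U_k}\to\Pi_C^{(p)}\]
is compatible with the projections to $G_{L_k,S}^{(p)}$, which is a quotient of $G(N/L_k)$. It maps the geometric fundamental group of $Y$ onto an open subgroup of $\Delta$. By (C3), it is induced by a dominant morphism $x':Y\to C\otimes L_k$. The Kummer classes of the units of $C$ come from $\Pi_C^{(p)}$. Hence $\theta(x-\lambda)=x'-\lambda$ for all $\lambda\in\Lambda$, as required.

Since $U$ is $p$-rigid, there is a unique ring homomorphism $h:A\to F$ which is given by $\tau$ on constants and satisfies
\begin{equation}\label{char}
\kappa(h(u))=\sigma^*\kappa(u)\qquad\text{for all }u\in A^\times.
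\end{equation}
By \eqref{char}, the $p$-power roots of $h(u)$ generate coverings \'etale over some $V_k$. So $h(u)$ has trivial divisor, and it is a unit on the normal scheme $V_k$. The ring $A$ is generated by $\mathcal O_L$ and $A^\times$, so $h(A)$ consists of regular functions. By uniqueness, $h$ is $G(L/K)$-equivariant. Taking invariants, we get $\mathcal O(U)\to\mathcal O(V)$, which defines $r(\sigma)$.

Conjugating $\sigma$ by an element of $\Pi_U$ changes $h$ by the action of an element of $G(L/K)$, and does not change $r(\sigma)$. If $\sigma$ is induced by $f$, then $\tau=f^*$ by the uniqueness of $\tau$, and $h=f^*$ by the uniqueness of $h$.

(iii) By Proposition \ref{cyc}, small schemes with isomorphic fundamental groups have the same invertible primes, hence the same prime $p$. The uniqueness of $\tau$ and the characterization \eqref{char} show that $r$ is compatible with composition. As $r(\mathrm{id})=\mathrm{id}$, the morphism $r(\sigma^{-1})$ is inverse to $r(\sigma)$.
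\end{proof}

\begin{thebibliography}{SGA1}

\bibitem[CC]{CC} Chenevier, G., Clozel, L., Corps de nombres peu ramifi\'es et formes automorphes autoduales, J. Amer. Math. Soc. 22 (2009), 467--519.

\bibitem[Da]{Da} Dasgupta, S., Ranks of matrices of logarithms of algebraic numbers, I: The theorems of Baker and Waldschmidt--Masser, Essential Number Theory 2 (2023), 93--138.

\bibitem[Ek]{Ek} Ekedahl, T., An effective version of Hilbert's irreducibility theorem, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91, Birkh\"auser, 1990, 241--249.

\bibitem[FJ]{FJ} Fried, M., Jarden, M., Field arithmetic, Third edition, Springer-Verlag, 2008.

\bibitem[Gr]{Gr} Grothendieck, A., Brief an G. Faltings, in Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. 242, 1997, 49--58.

\bibitem[Ho]{Ho} Hoshi, Y., A note on an anabelian open basis for a smooth variety, Tohoku Math. J. 72 (2020), 537--550.

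\bibitem[Iv1]{Iv1} Ivanov, A., On some anabelian properties of arithmetic curves, Manuscripta Math. 144 (2014), 545--564.

\bibitem[Iv2]{Iv2} Ivanov, A., On a generalization of the Neukirch-Uchida theorem, Moscow Math. J. 17 (2017), 371--383.

\bibitem[Mo]{Mo} Mochizuki, S., The local pro-$p$ anabelian geometry of curves, Invent. Math. 138 (1999), 319--423.

\bibitem[MTa]{MTa} Mochizuki, S., Tamagawa, A., The algebraic and anabelian geometry of configuration spaces, Hokkaido Math. J. 37 (2008), 75--131.

\bibitem[MTs]{MTs} Mochizuki, S., Tsujimura, S., Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves, RIMS Preprint 1974 (2023).

\bibitem[Na]{Na} Nakamura, H., Galois rigidity of the \'etale fundamental groups of punctured projective lines, J. Reine Angew. Math. 411 (1990), 205--216.

\bibitem[NSW]{NSW} Neukirch, J., Schmidt, A., Wingberg, K., Cohomology of number fields, Second edition, Springer-Verlag, 2008.

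\bibitem[Po]{Po} Pop, F., On Grothendieck's conjecture of birational anabelian geometry, Ann. of Math. 139 (1994), 145--182; Part II, preprint, 1995.

\bibitem[Sch]{Sch} Schmidt, A., \"Uber Pro-$p$-Fundamentalgruppen markierter arithmetischer Kurven, J. Reine Angew. Math. 640 (2010), 203--235.

\bibitem[SGA1]{SGA} Grothendieck, A., Rev\^etements \'etales et groupe fondamental, Lecture Notes in Math. 224, Springer-Verlag, 1971.

\bibitem[Shi1]{Shi1} Shimizu, R., The Neukirch-Uchida theorem with restricted ramification, J. Reine Angew. Math. 785 (2022), 187--217.

\bibitem[Shi2]{Shi2} Shimizu, R., The pro-$p$ anabelian geometry of number fields with a complex prime, preprint, arXiv:2612.29355.

\bibitem[SS]{SS} Schmidt, A., Stix, J., Anabelian geometry with \'etale homotopy types, Ann. of Math. 184 (2016), 817--868.

\bibitem[St]{St} Stix, J., A monodromy criterion for extending curves, Int. Math. Res. Not. 2005, no. 29, 1787--1802.

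\bibitem[SY]{SY} Shimizu, R., Yamaguchi, N., \'Etale fundamental groups of smooth arithmetic surfaces and the Grothendieck conjecture, J. Number Theory 293 (2027), 453--480; arXiv:2511.06725.

\bibitem[Ta]{Ta} Tamagawa, A., The Grothendieck conjecture for affine curves, Compositio Math. 109 (1997), 135--194.

\bibitem[Wa]{Wa} Waldschmidt, M., Transcendance et exponentielles en plusieurs variables, Invent. Math. 63 (1981), 97--127.

\end{thebibliography}
\end{document}
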